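\documentclass[10pt]{amsart}
\usepackage{amsmath,amsthm,amssymb}
\newtheorem{thrm}{Theorem}[section]
\newtheorem{lmm}[thrm]{Lemma}
\newtheorem{prpstn}[thrm]{Proposition}
\newtheorem{crllry}[thrm]{Corollary}
\newtheorem*{qstn}{Question}
\numberwithin{equation}{section}
\newcommand{\R}{\mathbb{R}}
\newcommand{\Z}{\mathbb{Z}}
\newcommand{\E}{\mathbb{E}}
\newcommand{\cH}{\mathcal{H}}
\newcommand{\cK}{\mathcal{K}}
\newcommand{\cR}{\mathcal{R}}
\newcommand{\cC}{\mathcal{C}}

\begin{document}
\title[Simultaneous small fractional parts of quadratic forms]{The optimal exponent for simultaneous small fractional parts of quadratic forms}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
We prove that there is an absolute constant $s_0$ such that any $k$ real quadratic forms in $s_0$ variables satisfy $\max_i\|Q_i(\mathbf n)\|\ll x^{-2/k+o(1)}$ at some non-zero integer point with $|\mathbf n|\le x$. The exponent $2/k$ is best possible for every $k$. Baker and Harman approached it with a number of variables depending on $k$ and on the accuracy of the exponent, while Maynard's theorem gives $c/k$ for a small constant $c$. We also find the asymptotically exact exponent in the one-variable problem, in any degree, when all but a vanishing proportion of the polynomials are linear.
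\end{abstract}
\maketitle

\section{Introduction}

Our subject is the following problem.

\begin{qstn}
Let $Q_1,\dots,Q_k$ be real quadratic forms in $s$ variables. How close to integers can all of their values be at a single non-zero $\mathbf n\in\Z^s$ with $|\mathbf n|\le x$?
\end{qstn}

Write $\|t\|$ for the distance from $t$ to $\Z$. There is a limit which no number of variables can overcome. Take $R=(2x^2)^{1/k}$ and $Q_i(\mathbf n)=|\mathbf n|^2/R^i$, where $|\cdot|$ is the Euclidean norm. By considering the least $i$ with $Q_i(\mathbf n)\le 1/2$, we find that
\begin{equation}\label{eq:Limit}
\min_{0<|\mathbf n|\le x}\ \max_{i\le k}\|Q_i(\mathbf n)\|\ge \tfrac14 x^{-2/k}.
\end{equation}

For one form, Heilbronn \cite{Heilbronn} obtained the bound $x^{-1/2+o(1)}$ when $s=1$, and Danicic \cite{Danicic} obtained $x^{-s/(s+1)+o(1)}$ in general. Schinzel, Schlickewei and Schmidt \cite{SSS} found exponents tending to $2$ as $s\to\infty$; see also Heath-Brown \cite{HB}. Baker and Harman \cite{BH} extended this to systems, reaching the exponent $2/k-\eta$ once $s$ is large in terms of $k$ and $\eta$. Baker's book \cite{Baker} gives an account of the earlier part of this work.

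When $s$ is fixed and $k$ is large, the strongest results we know come from the one-variable theory. For $k$ polynomials of degree at most $d$ without constant term, Maynard \cite{Maynard} proved the exponent $c_d/k$, improving on the order $1/k^2$ which goes back to Schmidt \cite{Schmidt}. Lau \cite{Lau} showed that any $c_d<1/(10.5d(d-1))$ is admissible. For quadratic forms this gives essentially $1/(21k)$.

We show that a bounded number of variables is enough to attain the exponent in \eqref{eq:Limit}, however many forms there are.

\begin{thrm}\label{thrm:Main}
Let $k\ge1$ and $\eta>0$. There is a constant $C_{k,\eta}$ with the following property.

Let $Q_1,\dots,Q_k$ be real quadratic forms in $s\ge10^5$ variables, let $\epsilon_1,\dots,\epsilon_k\in(0,1/2]$, and write $\Delta=\prod_i\epsilon_i$. If $x\ge C_{k,\eta}\Delta^{-1/2-\eta}$, then some $\mathbf n\in\Z^s$ satisfies
\[
0<|\mathbf n|\le x,\qquad \|Q_i(\mathbf n)\|\le\epsilon_i\quad(1\le i\le k).
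\]
\end{thrm}

The forms are arbitrary: they need not be diagonal, and there is no condition on rank or signature. Equal values of the $\epsilon_i$ answer the Question for all $s\ge10^5$ and all $k$.

\begin{crllry}
Any $k$ real quadratic forms in at least $10^5$ variables satisfy
\[
\min_{0<|\mathbf n|\le x}\ \max_{i\le k}\|Q_i(\mathbf n)\|\ll_{k,\eta}x^{-2/k+\eta}
\]
for every $\eta>0$. For no value of $k$ can the exponent $2/k$ be increased.
\end{crllry}

A simpler form of the argument gives a sharp result in one variable.

\begin{thrm}\label{thrm:One}
Let $d\ge2$ and $\eta>0$. There is $C=C(d,\eta)$ with the following property. Let $\beta_1,\dots,\beta_\ell\in\R$, let $f_1,\dots,f_k\in\R[X]$ have degree at most $d$ and vanish at $0$, and let $\delta_j,\epsilon_i\in(0,1/2]$. If
\[
x\ge C_{d,k,\ell,\eta}\prod_{j\le \ell}\delta_j^{-2-\eta}\prod_{i\le k}\epsilon_i^{-C},
\]
then some integer $1\le n\le x$ has $\|\beta_jn\|\le\delta_j$ for all $j$ and $\|f_i(n)\|\le\epsilon_i$ for all $i$.
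\end{thrm}

The case $\ell=0$ is Maynard's theorem. The new feature is the exponent $2$, which is independent of the degree and cannot be lowered. To see this, take distinct primes $q_1,\dots,q_\ell\in[b,2b]$ with $b$ large, and put
\[
\beta_j=1/q_j,\qquad f_1(n)=n^2\sum_j1/q_j,\qquad f_2=\lceil b^{1/2}\rceil f_1,\qquad \epsilon=b^{-1/2}/(4\ell).
\]
Suppose that $1\le n<b^\ell$ and $\|\beta_jn\|\le\epsilon$ for all $j$. Then $n\equiv\xi_j\pmod{q_j}$ with $|\xi_j|\le\epsilon q_j$, so $f_1(n)$ is congruent modulo $1$ to $\sum_j\xi_j^2/q_j\in[1/(2b),1/2]$. It follows that $\|f_1(n)\|>\epsilon$ or $\|f_2(n)\|>\epsilon$. Hence, if $2\le k=o(\ell)$, the best exponent for such systems is $(1+o(1))/(2\ell)$.

We do not determine the exponent for general systems in one variable, and we do not improve its dependence on the degree. The number $10^5$ is surely much too large. Very small values would be hard to reach, since Theorem \ref{thrm:Main} in $s$ variables, applied to the forms $\alpha_in_j^2$, gives the exponent $2/(sk)-o(1)$ for $\alpha_1n^2,\dots,\alpha_kn^2$.

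\section{Outline}

Let $B_h$ be the bilinear form attached to $\sum_ih_iQ_i$. Fourier analysis finds a solution unless the exponential sum of $B_h$ is large for many $h$ in a box of size $M\asymp\Delta^{-1}$. We measure this by a \emph{height} $H(B_h)$. Over $\mathbb F_p$ it would be $p^{\operatorname{rank}B_h}$, and the normalized sum is $O(H(B_h)^{-1/2})$. As in the work of Schmidt and Maynard, many forms of small height should let us restrict the variables so that many $B_h$ become trivial.

The difficulty is that there is no slack. We begin with about $M^{s/2}$ points, so making $G$ times as many forms trivial may cost a factor of only $G^{s/2}$ in the number of points. The one-variable move is to make the variable a multiple of a denominator $q$. In $s$ variables this costs $q^s$, although $q^{1/2}$ forms of rank one modulo $q$ already spoil the Fourier analysis. We must instead find a large subspace on which many of the forms vanish, at a cost independent of both $s$ and $k$.

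Our tool is an inequality for symmetric forms $S,S'$ and $B=S-S'$, which over a field reads
\begin{equation}\label{eq:Model}
\operatorname{rank}(B|_{\ker S})+\operatorname{rank}(B|_{\ker S'})\le\operatorname{rank}B.
\end{equation}
Suppose that $\cR$ is a set of low rank forms whose sumsets grow slowly. Apply \eqref{eq:Model} with $B\in\cR$ and $S'\in r\cR$. By the pigeonhole principle there is one kernel on which a large part of $\cR$ has its rank halved. On iterating, the costs form a geometric series. A preliminary argument with denominators supplies a set with the required slow growth.

This deals with heights exceeding a small power of $M$. The forms of smaller height are responsible for \eqref{eq:Limit}. They are linear functions of $h$ on one subspace, and so can be counted by a volume. Shrinking the range by $T^{1/2}$, or passing to multiples of $p$, then gains $T$ or $p^2$ at a cost of $T^{s/2}$ or $p^s$. This is exactly the rate we can afford. Rather than iterate these moves, we choose a restriction of the variables which is extremal for all of them.

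\section{Acknowledgements}

The increment strategy is that of Schmidt \cite{Schmidt} and Maynard \cite{Maynard}, and Lemma \ref{lmm:Orders} and its proof are adapted from \cite[Lemma 7.1]{Maynard}. The lattice in Lemma \ref{lmm:Kernel} goes back to Davenport \cite{Davenport}, and the minorant in Lemma \ref{lmm:Minorant} is a discrete version of a construction of Yudin \cite{Yudin}. Proposition \ref{prpstn:Large} is in the spirit of Flanders' theorem \cite{Flanders} on linear spaces of low rank matrices. Repeated reduction of a rank by a fixed factor also appears in work on tensors by Lampert \cite{Lampert} and by Chen and Ye \cite{CY}.

\section{Notation}

Until Section \ref{sec:One} we take $s=10^5$, setting any further variables to zero, and we assume that $\eta<1/2$. Implied constants may depend on $k$ and $\eta$. We write $e(t)=e^{2\pi it}$, and $r\cR$ for the $r$-fold sumset of $\cR$. Put
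\[
K_i=\lceil k/\epsilon_i\rceil,\qquad \cK=\prod_i[-2K_i,2K_i],\qquad \cH=\cK\cap\Z^k,\qquad M=\#\cH\asymp\Delta^{-1}.
\]
For $h\in\R^k$, let $B_h$ be the symmetric bilinear form with $B_h(u,u)=\sum_ih_iQ_i(u)$.

Let $X$ be a lattice with a Euclidean norm on $X_\R=X\otimes\R$. We write $X(a)$ for its set of points of norm at most $a$, and $|X|=\#X(1)$. For a linear form $\xi$, let $\|\xi\|_X$ be its distance from the dual lattice $X^*$. For a bilinear form $B$, let $|B|$ be its operator norm, let $\|B\|_X$ be its distance from the forms which are integral on $X\times X$, and put $Bu=B(u,\cdot)$.

A homomorphism of lattices $Y\to X$ is \emph{proper} if $\dim Y\le\dim X$, it does not increase norms, and it sends no non-zero point of $Y(1)$ to zero. It need not be injective. Let $X_0$ be $\Z^s$ with the norm $|\cdot|/x$. A \emph{frame} is a lattice $X$ such that $X(1)$ spans $X_\R$, together with a proper map $X\to X_0$. A frame $Y$ \emph{refines} $X$ if its map factors through a proper map $Y\to X$. Forms are pulled back along these maps without change of notation, so that $\|\cdot\|_Y\le\|\cdot\|_X$.

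If a frame $X$ has successive minima $\lambda_1\le\dots\le\lambda_m\le 1$, put $y(X)=1/\lambda_m$ (or $\infty$ if $m=0$). Non-zero elements of $X^*$ have norm at least $y(X)$, and non-zero integral bilinear forms have norm at least $y(X)^2$. We use the standard fact \cite[Chapter 3]{TV} that a symmetric convex body $\cC$ whose points in a lattice $\Gamma$ span the space contains $\asymp\operatorname{vol}(\cC)/\det\Gamma$ such points. With Minkowski's second theorem this gives $|X|\asymp1/\det X\asymp1/(\lambda_1\cdots\lambda_m)$. By the pigeonhole principle, $\#X(a)\gg a^m|X|$ for $0<a\le1$.

For a sublattice $\Lambda\supseteq qX$ and $t\ge1$, let $(\Lambda,t)$ denote $\Lambda$ with the norm $t|\cdot|$. If $qt\le y(X)$, this is a frame refining $X$, and
\[
|(\Lambda,t)|\asymp|X|/\kappa(\Lambda,t),\qquad\text{where }\kappa(\Lambda,t)=[X:\Lambda]\,t^m.
\]
The operator norm of $B$ on $(\Lambda,t)$ is $|B|/t^2$.

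\section{The main argument}

We call $h$ \emph{trivial} on a frame $X$ if $\|B_h\|_X\le1/10$. Let $N(X)\ge1$ be the number of trivial $h\in\cH$; it does not decrease under refinement. Define the height of a bilinear form by
\[
H_X(B)=\frac{|X|}{\#\{u\in X(1):\|Bu\|_X\le1\}}.
\]
The first proposition is the Fourier-analytic criterion for a solution.

\begin{prpstn}[Large heights give a solution]\label{prpstn:Fourier}
There is $c_k>0$ with the following property. Suppose that a frame $X$ satisfies $c_k|X|N(X)\ge M$ and
\[
\sum_{\substack{h\in\cH\\ h\text{ not trivial on }X}}H_X(B_h)^{-1/2}\le c_kN(X).
\]
Then the conclusion of Theorem \ref{thrm:Main} holds.
\end{prpstn}

To choose the frame, put
\[
\mu(X)=\frac{M^{1+\eta}}{N(X)}\ge M^\eta,\qquad \omega(X)=\frac{s+\dim X}{4}+\eta,\qquad \Phi(X)=|X|\,\mu(X)^{-\omega(X)}.
\]
A proper map is injective on $X(1/2)$, so $|X|\ll|X_0|$ and $\Phi$ takes finitely many values. Call $X$ \emph{extremal} if it maximizes $\Phi$ and $\Phi(X)\ge1$. For such a frame we abbreviate $m=\dim X$, $\mu=\mu(X)$ and $\omega=\omega(X)$. Then $|X|\ge\mu^\omega$, so $m\ge1$. Also $\omega\ge m/2+\eta$ and $\omega\ge25000$. Extremality gives
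\begin{equation}\label{eq:Extremal}
N(Y)\le N(X)\Bigl(\frac{|X|}{|Y|}\Bigr)^{1/\omega}\quad\text{for every refinement $Y$ of $X$}.
\end{equation}
If $Y$ is the part of $X$ in the span of vectors attaining the first $m-1$ minima, then $|Y|\gg|X|/y(X)$ and $\omega(Y)=\omega-1/4$. Since $\Phi(Y)\le\Phi(X)$, we obtain
\begin{equation}\label{eq:Balanced}
y(X)\gg\mu^{1/4}.
\end{equation}

The second proposition is the heart of the proof.

\begin{prpstn}[Few forms up to a given height]\label{prpstn:Large}
Let $\delta>0$, let $M$ be large in terms of $k,\eta,\delta$, and let $X$ be extremal. For every $H\ge\mu^\delta$,
\[
\#\{h\in\cH:H_X(B_h)\le H\}\le H^{9/20}N(X).
\]
\end{prpstn}

The third removes the heights which the second does not control.

\begin{prpstn}[The smallest heights can be removed]\label{prpstn:Small}
There is $\delta=\delta(k,\eta)>0$ with the following property. Let $M$ be large in terms of $k$ and $\eta$, and let $X$ be extremal. Then there are $H_0\in[\mu^\delta,\mu]$ and a refinement $Y$ of $X$ such that:
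\begin{enumerate}
\item $|X|\le H_0|Y|$, and $H_X(B)\le H_0^{1/20}H_Y(B)$ for every $B$.
\item The sum of $H_Y(B_h)^{-1/2}$ over those $h\in\cH$ which are not trivial on $Y$ and have $H_Y(B_h)\le H_0$ is at most $c_kN(Y)/2$.
\end{enumerate}
\end{prpstn}

\begin{proof}[Proof of Theorem \ref{thrm:Main} assuming the propositions]
After reducing $\epsilon_1$ by a constant factor and taking $C_{k,\eta}$ large, we may assume that $M$ is large and $x\ge M^{1/2+\eta}$. Then
\[
\Phi(X_0)\gg x^sM^{-(1+\eta)(s/2+\eta)}\ge M^{\eta(s/2-1-\eta)},
\]
so an extremal frame $X$ exists. Take $Y$ and $H_0$ from Proposition \ref{prpstn:Small}. For $H\ge H_0$, Proposition \ref{prpstn:Large} gives
\[
\#\{h\in\cH:H_Y(B_h)\le H\}\le(H^{21/20})^{9/20}N(X)\le H^{1/2-1/40}N(Y).
\]
Summing over dyadic ranges, the $h$ with $H_Y(B_h)>H_0$ contribute $O(H_0^{-1/40}N(Y))$ to the sum in Proposition \ref{prpstn:Fourier}. The other non-trivial $h$ contribute at most $c_kN(Y)/2$. Finally $|Y|N(Y)\ge\mu^{\omega-1}N(X)\ge\mu M$. Thus Proposition \ref{prpstn:Fourier} applies to $Y$.
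\end{proof}

\section{Fourier analysis and Proposition \ref{prpstn:Fourier}}

We first record that our counts are insensitive to the choice of radii.

\begin{lmm}[Changing radii]\label{lmm:Radii}
Let $\Gamma,\Gamma'$ be lattices in normed spaces $V,V'$ of dimension $O(1)$, and let $\phi:\Gamma\to V'$ be a homomorphism. Write $\|\cdot\|'$ for the distance to $\Gamma'$, and put $\nu=\#\{\gamma\in\Gamma:|\gamma|\le1,\ \|\phi\gamma\|'\le1\}$. Let $a,b>0$.
\begin{enumerate}
\item The number of $\gamma\in\Gamma$ with $|\gamma|\le a$ and $\|\phi\gamma-\xi\|'\le b$ is $\ll_{a,b}\nu$ for every $\xi\in V'$, and is $\asymp_{a,b}\nu$ for $\xi=0$.
\item A maximal subset of $\{\gamma\in\Gamma:|\gamma|\le a\}$ with $b$-separated images has size $\asymp_{a,b}\#\{\gamma\in\Gamma:|\gamma|\le1\}/\nu$.
\end{enumerate}
\end{lmm}

\begin{proof}
Given $a',b'>0$, split the set in (1) into boundedly many parts, on each of which $\gamma$ varies by at most $a'$ and $\phi\gamma$ by at most $b'$ modulo $\Gamma'$. Subtracting a point of a part embeds it in the set with parameters $a',b'$ and $\xi=0$. This proves (1). The lower bound in (2) follows from maximality and (1). For the upper bound, the translates of $\{|\gamma|\le1,\ \|\phi\gamma\|'\le b/3\}$ by the chosen points are disjoint and lie in the ball of radius $a+1$.
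\end{proof}

Thus $H_X(B)$ is comparable to both the packing number and the covering number of $\{Bu:u\in X(a)\}$ at scale $b$ for $\|\cdot\|_X$, for any fixed $a,b$.

\begin{lmm}[Properties of heights]\label{lmm:Heights}
We have $H_X(B+B')\ll H_X(B)H_X(B')$. If $Y$ refines $X$ then $H_Y(B)\ll H_X(B)$. If moreover $Y=(\Lambda,t)$, then $H_X(B)\ll\kappa(\Lambda,t)^2H_Y(B)$.
\end{lmm}

\begin{proof}
The first claim follows from covering numbers and the second from packing numbers. For the third, $X(1)$ is covered by $O(\kappa(\Lambda,t))$ translates of $Y(1)$, and a unit ball for $\|\cdot\|_Y$ is covered by $O(\kappa(\Lambda,t))$ unit balls for $\|\cdot\|_X$.
\end{proof}

\begin{lmm}[A minorant with non-negative coefficients]\label{lmm:Minorant}
There is a real function $\psi(t)=\sum_{h\in\cH}a_he(h\cdot t)$ with $0\le a_h\ll1$, and $a_h\gg1$ for $h\in\frac14\cK$, such that $\psi(t)\le0$ unless $\|t_i\|\le\epsilon_i$ for all $i$.
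\end{lmm}

\begin{proof}
Let $\varphi(h)=\prod_i\cos(\pi h_i/2K_i)$ if $|h_i|\le K_i$ for all $i$, and $\varphi(h)=0$ otherwise. Put $F(t)=\sum_{h\in\Z^k}\varphi(h)e(h\cdot t)$ and $G(t)=\sum_i\sin^2(\pi t_i)/(4\epsilon_i^2)$, and take $\psi=F^2(1-G)/M$. The sign condition holds because $|\sin\pi t|\ge2\|t\|$. The $h$-th Fourier coefficient of $F\sin^2(\pi t_i)$ is
\[
\tfrac14\bigl(2\varphi(h)-\varphi(h+\mathbf e_i)-\varphi(h-\mathbf e_i)\bigr)\le\sin^2(\pi/4K_i)\,\varphi(h),
\]
so that of $FG$ is at most $\varphi(h)/2$. Hence $a_h\ge(\varphi*\varphi)(h)/(2M)$, which gives both lower bounds. Also $\int F^2G\le\frac12\int F^2$, and so $a_h\le\int|\psi|\ll1$.
\end{proof}

\begin{proof}[Proof of Proposition \ref{prpstn:Fourier}]
Fix a smooth radial function $w:X_\R\to[0,1]$ supported in the unit ball and equal to $1$ on the ball of radius $1/2$. Put $S(h)=\sum_{u\in X}w(u)e(B_h(u,u))$. Since $X^*$ is $1$-separated and $1/\det X\asymp|X|$, Poisson summation gives
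\begin{align*}
|S(h)|^2&\le\sum_{u\in X(2)}\Bigl|\sum_{v\in X}w(v)w(u+v)e(2B_h(u,v))\Bigr|\\
&\ll|X|\sum_{u\in X(4)}(1+\|B_hu\|_X)^{-s-1}\ll\frac{|X|^2}{H_X(B_h)}.
\end{align*}
In the last step we used Lemma \ref{lmm:Radii}, by which $O(T^s|X|/H_X(B_h))$ of the $u$ have $\|B_hu\|_X\le T$ when $T\ge1$.

If $h$ is trivial then $\operatorname{Re}S(h)\gg|X|$. By Lemma \ref{lmm:Radii} there are $\gg N(X)$ trivial integer points $h\in\frac14\cK$. So for small enough $c_k$,
\[
\sum_{u\in X}w(u)\psi(Q_1(u),\dots,Q_k(u))=\sum_{h\in\cH}a_h\operatorname{Re}S(h)\gg|X|N(X).
\]
The term $u=0$ is $O(M)$, and therefore some non-zero $u\in X(1)$ gives a positive term. Its image in $\Z^s$ is the required point.
\end{proof}

\section{Halving heights and Proposition \ref{prpstn:Large}}

We need a substitute for the kernel of a symmetric form $S$ on a frame $X$. Give $X\times X^*$ the norm $2(|u|^2+|Su-z|^2)^{1/2}$. Let $K(S)$ consist of all points of $X\times X^*$ in the real span of those of norm at most $1$, and map it to $X$ by $(u,z)\mapsto u$.

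\begin{lmm}[Kernels are refinements]\label{lmm:Kernel}
The lattice $K(S)$ is a frame refining $X$, and $|K(S)|\gg|X|/H_X(S)$.
\end{lmm}

\begin{proof}
If $(u,z)$ and $(u',z')$ have norm at most $1$, then by the symmetry of $S$ the integer
\[
z(u')-z'(u)=(z-Su)(u')-(z'-Su')(u)
\]
has absolute value at most $1/4$, and so vanishes. Thus $K(S)$ is isotropic for the standard symplectic form, and $\dim K(S)\le\dim X$. If $(0,z)$ has norm at most $1$ then $|z|\le1/2$, so $z=0$. Hence the map is proper. Every $u\in X(1/4)$ with $\|Su\|_X\le1/4$ lifts to $K(S)(1)$, and Lemma \ref{lmm:Radii} gives the size bound.
\end{proof}

\begin{lmm}[Forms of small height are nearly rational]\label{lmm:Rational}
Let $B$ be symmetric, and suppose that $H_X(B)/y(X)$ is smaller than a suitable absolute constant. Then there is a rational bilinear form $A$ such that $X_A=\{u\in X:Au\in X^*\}$ satisfies
\[
[X:X_A]\,(1+|B-A|)\ll H_X(B).
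\]
The order of $A$ modulo integral forms divides $[X:X_A]$.
\end{lmm}

\begin{proof}
A proper subspace contains $O(|X|/y(X))$ points of $X(1)$, as one sees by translating it by multiples of a lattice vector of norm at most $1/y(X)$ lying outside it. So by Lemma \ref{lmm:Kernel} the image of $K=K(B)$ spans $X_\R$. Since $\dim K\le\dim X$, the space $K_\R$ is the graph of a rational map $A$, and $K$ projects isomorphically onto $X_A$. From the definition of the norm,
\[
\det K\gg[X:X_A](1+|B-A|)\det X.
\]
Now use $1/\det K\asymp|K|\gg|X|/H_X(B)$. The last assertion holds because $[X:X_A]X\subseteq X_A$.
\end{proof}

The next lemma is the analogue of \eqref{eq:Model}.

\begin{lmm}[One of two kernels halves the height]\label{lmm:Halving}
Let $S,S'$ be symmetric forms on a frame $X$, and let $B=S-S'$. Then
\[
H_{K(S)}(B)\,H_{K(S')}(B)\ll H_X(B).
\]
\end{lmm}

\begin{proof}
Write $K=K(S)$ and $K'=K(S')$. Let $u\in X(1)$ be the image of a point of $K(1)$. Then $\|Su\|_{K'}\le\|Su\|_X\le1/2$. On $K'$, the linear form $S'u$ is
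\[
(u',z')\longmapsto z'(u)+(S'u'-z')(u).
\]
The first term is integral and the second has norm at most $1/2$. Hence $\|Bu\|_{K'}\le1$.

Choose $\gg H_K(B)$ images $u_i$ of points of $K(1)$ such that the $Bu_i$ are $1$-separated for $\|\cdot\|_K$, and hence for $\|\cdot\|_X$. Choose $\gg H_{K'}(B)$ images $u_j'$ of points of $K'(1)$ such that the $Bu_j'$ are $3$-separated for $\|\cdot\|_{K'}$. Then the forms $B(u_i+u_j')$ are $1$-separated for $\|\cdot\|_X$. This is clear for two with the same $j$, and two with different $j$ are at distance at least $3-2$ for $\|\cdot\|_{K'}$. As $u_i+u'_j\in X(2)$, there are $O(H_X(B))$ of them.
\end{proof}

\begin{lmm}[Many orders give many sums]\label{lmm:Orders}
Let $\gamma>0$ and $j\ge1$, and let $H$ be large in terms of both. Suppose that a subset $\mathcal A$ of an abelian group contains at least $H^\gamma$ elements with distinct orders, all at most $H^2$. Then $\#(j\mathcal A)\ge H^{4\gamma j/5}$.
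\end{lmm}

\begin{proof}
Let $\mathcal D$ be this set of orders, and put $\rho=\gamma/25$. Choose $g$ to maximize $g^\rho\#\{q\in\mathcal D:g\mid q\}$, and let $\mathcal E=\{q/g:q\in\mathcal D,\ g\mid q\}$. Then $\#\mathcal E\ge H^{23\rho}$, and each integer $a$ divides a proportion at most $a^{-\rho}$ of $\mathcal E$. For $q\in\mathcal E$, let $\alpha_q$ be $g$ times an element of $\mathcal A$ of order $gq$. It has order $q$.

Put $D=H^{\rho/j}$. For fixed $q\in\mathcal E$, the divisor bound shows that a proportion at most $H^{o(1)}D^{-\rho}$ of $q'\in\mathcal E$ have $\gcd(q,q')>D$. So at least half of the tuples $(q_1,\dots,q_j)\in\mathcal E^j$ have all pairwise greatest common divisors at most $D$. For such a tuple, let $n\le H^{2j}$ be the order of $\alpha_{q_1}+\dots+\alpha_{q_j}$. Then $q_i$ divides $n\prod_{l\ne i}q_l$, and hence divides $n\prod_{l\ne i}\gcd(q_i,q_l)$. The last product is at most $H^\rho$, so the sum leaves at most $H^{\rho+o(1)}$ choices for each $q_i$. There are therefore at least $H^{(22\rho-o(1))j}$ distinct sums, each of which is $g$ times an element of $j\mathcal A$.
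\end{proof}

For the rest of this section we are in the setting of Proposition \ref{prpstn:Large}. Implied constants may depend on $\delta$, and $N=N(X)$.

\begin{lmm}[A slowly growing set]\label{lmm:Slow}
If the conclusion of Proposition \ref{prpstn:Large} fails, then there are $G\ge\mu^\delta$ and a set $\cR\subseteq\Z^k\cap O(1)\cK$ such that $H_X(B_h)\ll G$ for all $h\in\cR$, and
\[
\#\cR\gg G^{1/5}N,\qquad \#(r\cR)\ll_rG^{11}N\quad(r\ge1).
\]
\end{lmm}

\begin{proof}
Let $H\ge\mu^\delta$ be such that $\cR^*=\{h\in\cH:H_X(B_h)\le H\}$ has more than $H^{9/20}N$ elements. Since $M\le\mu N$, the sumset bound is automatic when $G\ge\mu^{1/11}$. So if $H\ge\mu^{1/11}$ we take $\cR=\cR^*$ and $G=H$.

Suppose that $H<\mu^{1/11}$. By \eqref{eq:Balanced} and Lemma \ref{lmm:Rational}, each $h\in\cR^*$ has a rational form $A_h$, of order $q_h\ll H$ modulo integral forms, with $|B_h-A_h|\ll H/q_h$.

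\smallskip
\textbf{Case 1: the $q_h$ take at most $H^{1/4}$ values.} Take $G=H$, and let $\cR$ consist of the $h\in\cR^*$ with the most popular value $q$. Put $t=1+(H/q)^{1/2}$, so that $qt\ll H$, and let $Y=(qX,t)$. Every $h\in r\cR$ has $\|B_h\|_Y\ll_r1$. By Lemma \ref{lmm:Radii} and \eqref{eq:Extremal},
\[
\#(r\cR)\ll_rN(Y)\ll H^{m/\omega}N\le H^2N.
\]

\textbf{Case 2: the $q_h$ take more than $H^{1/4}$ values.} Let $j$ be least with $G=H^j\ge\mu^{1/11}$. Then $j\ll1$ and $G\le\mu^{2/11}$. By Lemma \ref{lmm:Orders}, the sums $A_{h_1}+\dots+A_{h_j}$ occupy at least $G^{1/5}$ classes modulo integral forms. Each has order $O(G)$, so different classes are at distance $\gg y(X)^2/G^2\gg\mu^{3/22}$. On the other hand, $B_{h_1+\dots+h_j}$ is within $O(\mu^{1/11})$ of the corresponding sum. We thus obtain $G^{1/5}$ elements of $j\cR^*$ whose forms are $1$-separated for $\|\cdot\|_X$. Let $\cR$ be the set of sums of one of these elements and a trivial $h\in\cH$. These sums are distinct, and their forms have height $O(G)$ by Lemma \ref{lmm:Heights}.
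\end{proof}

\begin{proof}[Proof of Proposition \ref{prpstn:Large}]
Suppose that the conclusion fails, and take $G$ and $\cR$ from Lemma \ref{lmm:Slow}. Starting from $Y_0=X$ and $\cR_0=\cR$, we construct successive refinements $Y_i$ and sets $\cR_i\subseteq\cR$ for $i\le19$, such that
\[
H_{Y_i}(B_h)\ll G^{2^{-i}}\qquad(h\in\cR_i).
\]
Put $D_i=G^{11}N/\#\cR_i\gg1$ and $r_i=\lceil360(3/2)^i\rceil$. Since $\#((r_i+1)\cR_i)\ll D_i\#\cR_i$, there is an $r$ with $1\le r\le r_i$ and
\[
\#((r+1)\cR_i)\ll D_i^{1/r_i}\#(r\cR_i).
\]
For each pair $(h,g)\in\cR_i\times r\cR_i$, apply Lemma \ref{lmm:Halving} in the frame $Y_i$. It shows that $B_h$ has height $O(G^{2^{-i-1}})$ on $K(B_g)$ or on $K(B_{g+h})$. If the first alternative holds for at least half of the pairs, then one value of $g$ serves for half of $\cR_i$. Otherwise one value of $g+h$ serves for at least
\[
\frac{\#\cR_i\,\#(r\cR_i)}{2\,\#((r+1)\cR_i)}\gg D_i^{-1/r_i}\#\cR_i
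\]
elements $h$. Let $Y_{i+1}$ be the kernel so chosen, and $\cR_{i+1}$ the set of $h$ which it serves. In either case Lemmas \ref{lmm:Heights} and \ref{lmm:Kernel} give
\[
D_{i+1}\ll D_i^{1+1/r_i},\qquad |Y_i|/|Y_{i+1}|\ll G^{(r_i+1)2^{-i}}.
\]
We have $D_0\ll G^{10.8}$, $\sum_i1/r_i\le1/120$ and $\sum_i(r_i+1)2^{-i}\le1444$. As $10.8\exp(1/120)<10.891$, it follows that
\[
\#\cR_{19}\gg G^{0.109}N,\qquad |X|/|Y_{19}|\ll G^{1444}.
\]

The remaining heights are $O(U)$, where $U=G^{2^{-19}}$, and we can afford to remove them crudely. Let $Y'$ be the part of $Y_{19}$ in the span of $Y_{19}(U^{-3})$. Then $y(Y')\ge U^3$ and $|Y'|\gg U^{-3s}|Y_{19}|$. By Lemmas \ref{lmm:Heights} and \ref{lmm:Rational}, for $h\in\cR_{19}$ the form $B_h$ on $Y'$ is within $O(U)$ of a rational form of order $O(U)$. A proportion $\gg1/U$ of these $h$ share one order $q$, and they are all trivial on $Y=(qY',U)$. Since $5s<2^{19}$, Lemma \ref{lmm:Radii} now gives
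\[
N(Y)\gg G^{1/10}N,\qquad |X|/|Y|\ll G^{1444}U^{5s}\le G^{1445}.
\]
This contradicts \eqref{eq:Extremal}, because $\omega\ge25000$ and $G\ge M^{\eta\delta}$ is large.
\end{proof}

\section{Geometry of numbers and Proposition \ref{prpstn:Small}}

Let $X$ be extremal and $M$ large. In this section $|B|$ always denotes the operator norm on $X$. For each $h\in\cH$ with $H_X(B_h)\le\mu^{1/100}$, fix a form $A_h$ given by Lemma \ref{lmm:Rational}. The pairs $(h,A_h)$ lie in a real vector space of dimension at most $D=k+s^2$. For $L\le\mu^{1/100}$, let $W(L)$ be the span of those pairs with $H_X(B_h)\le L$.

Let $\theta>0$ be small in terms of $k$ and $\eta$. Two consecutive spaces among $W(\mu^{\theta^i/100})$, $0\le i\le D+1$, coincide. So there is an $L\in[\mu^{\theta^D/100},\mu^{1/100}]$ with $W(L)=W(L^\theta)$. Call this space $W$, and put
\[
R=L^{1/(10s)},\qquad H_0=R^{1/(4s)}.
\]
Thus $H_0\in[\mu^\delta,\mu]$ for some $\delta=\delta(k,\eta)>0$. Choose a basis of $W$ from the pairs with $H_X(B_h)\le L^\theta$, and let $q_0\ll L^{D\theta}$ be the product of the orders of the forms $A_h$ in this basis.

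Call $(\Lambda,t)$ \emph{admissible} if $\Lambda\subseteq q_0X$, $t\ge L^\theta$ and $\kappa(\Lambda,t)\le R$. By \eqref{eq:Balanced} it is then a frame, with $y(\Lambda,t)\ge y(X)/R\ge\mu^{1/5}$. For small $\theta$ the pair $(q_0X,L^\theta)$ is admissible. Define
\begin{align*}
\Gamma(\Lambda)&=\{(h,A)\in W:h\in\Z^k,\ A\text{ is integral on }\Lambda\},\\
\cC(t)&=\{(h,A)\in W:h\in\cK,\ |B_h-A|\le t^2/10\},\\
v(\Lambda,t)&=\operatorname{vol}\cC(t)/\det\Gamma(\Lambda),
\end{align*}
with $v=1$ if $W=0$.

\begin{lmm}[Trivial forms are counted by a volume]\label{lmm:Volume}
Let $(\Lambda,t)$ be admissible.
\begin{enumerate}
\item If $h\in\cH$, the form $qA$ is integral on $\Lambda$ for some positive integer $q\le R$, and $|B_h-A|\le Rt^2$, then $(h,A)\in W$.
\item $N(\Lambda,t)\asymp v(\Lambda,t)$.
\end{enumerate}
\end{lmm}

\begin{proof}
Put $q'=q[X:\Lambda]^2$. Then $q'A$ is integral on $X$ and $q'(1+|B_h-A|)\le2R^4$. The points $q'u$ with $u\in X(1/(2R^4))$ show that $H_X(B_h)\ll R^{4s}$, and so $H_X(B_h)\le L$. The form $A-A_h$ has order $O(L^2)$ and norm $O(L)$. By \eqref{eq:Balanced} it must vanish, which proves (1).

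By (1), each trivial $h\in\cH$ is the projection of a point of $\Gamma(\Lambda)\cap\cC(t)$, and conversely each such projection is trivial. The projection is injective on this set, since non-zero integral forms on a frame have norm at least $1$. The set contains our basis of $W$, so it has $\asymp v(\Lambda,t)$ elements.
\end{proof}

Put $\omega'=\omega-\eta/2\ge(m+\eta)/2$. From now on let $(\Lambda,t)$ be an admissible pair maximizing $v^{\omega'}/\kappa$. This exists by compactness. Write $\kappa=\kappa(\Lambda,t)$ and $\kappa_0=\kappa(q_0X,L^\theta)\ll L^{s(D+1)\theta}$. Maximality, Lemma \ref{lmm:Volume} and \eqref{eq:Extremal} give
\[
\frac{\kappa}{\kappa_0}\ll\Bigl(\frac{N(\Lambda,t)}{N(X)}\Bigr)^{\omega'}\ll\kappa^{\omega'/\omega}.
\]
Hence $\kappa\ll\kappa_0^{2\omega/\eta}$, and so $\kappa\le H_0^{1/100}$ if $\theta$ is small enough. In particular the constraint $\kappa\le R$ leaves room to refine further. Whenever $\Lambda'\subseteq\Lambda$ and $T\ge1$ satisfy $[\Lambda:\Lambda']T^{m/2}\le H_0^{2s}$, maximality gives
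\begin{equation}\label{eq:Exact}
\frac{v(\Lambda',tT^{1/2})}{v(\Lambda,t)}\le\bigl([\Lambda:\Lambda']\,T^{m/2}\bigr)^{1/\omega'}.
\end{equation}
There is no implied constant here, so we may use \eqref{eq:Exact} at small primes.

\begin{lmm}[The real errors are bounded]\label{lmm:Real}
There is $T=T(k,\eta)\ge1$ such that $|B_h-A|\le Tt^2/10$ for all $(h,A)\in W$ with $h\in\cK$.
\end{lmm}

\begin{proof}
If this fails for a given $T$, then after rescaling we find $w\in\cC(tT^{1/2})$ with $w/T$ on the boundary of $\cC(t)$. Choose a linear form $z$ on $W$ with $|z|\le1$ on $\cC(t)$ and $z(w)=T$. The section $z=0$ of $\cC(t)$ is the largest of its parallel sections. So the double cone over it with vertices $\pm w$ has volume at least $(T/D)\operatorname{vol}\cC(t)$. This cone lies in $\cC(tT^{1/2})$, and \eqref{eq:Exact} gives $T/D\le T^{m/(2\omega')}\le T^{s/(s+\eta)}$. This is false for large $T$.
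\end{proof}

Let $\mathcal G$ be the group of rational forms $A$ such that $(h,A)\in W$ for some $h\in\Z^k$, taken modulo the forms integral on $\Lambda$. For $A\in\mathcal G$ put $\Lambda_A=\{u\in\Lambda:Au\in\Lambda^*\}$.

\begin{lmm}[The rational parts have high rank]\label{lmm:Finite}
Let $q\le H_0^2$. If $A\in\mathcal G$ has order $q$, then $q$ is squarefree and $[\Lambda:\Lambda_A]\ge q^6$. There are at most $q$ such elements.
\end{lmm}

\begin{proof}
For $\Lambda'\subseteq\Lambda$, the ratio $v(\Lambda',t)/v(\Lambda,t)=[\Gamma(\Lambda'):\Gamma(\Lambda)]$ is the number of elements of $\mathcal G$ which are integral on $\Lambda'$. Let $p\le H_0^2$ be prime. Taking $\Lambda'=p\Lambda$ in \eqref{eq:Exact}, we see that the subgroup killed by $p^2$ has order at most $p^{m/\omega'}<p^2$. Thus the $p$-part of $\mathcal G$ has order $1$ or $p$, which proves the first and last claims.

If $A$ has order $p$, then $\Lambda_A\supseteq p\Lambda$ and $A$ is integral on $\Lambda_A$. So \eqref{eq:Exact} shows that $[\Lambda:\Lambda_A]$ is a power of $p$ of size at least $p^{\omega'}\ge p^6$. For $A$ of order $q$, use the inclusion $\Lambda_A\subseteq\Lambda_{(q/p)A}$ for each $p\mid q$.
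\end{proof}

\begin{proof}[Proof of Proposition \ref{prpstn:Small}]
Let $q_1$ be a large integer, put $P=q_1!$, and take $Y=(P\Lambda,tT^{1/2})$ with $T$ from Lemma \ref{lmm:Real}. Then $\kappa(Y)\ll_{q_1}H_0^{1/100}$. For large $M$ the frame $Y$ is admissible, and (1) follows from Lemma \ref{lmm:Heights}.

Let $h\in\cH$ be non-trivial on $Y$ with $H_Y(B_h)\le H_0$. Apply Lemma \ref{lmm:Rational} on $Y$ to obtain a form $A$. By Lemma \ref{lmm:Volume} we have $(h,A)\in W$, and so $\|B_h-A\|_Y\le1/10$ by Lemma \ref{lmm:Real}. Hence $A$ is not integral on $P\Lambda$; that is, $P^2A$ has order $q>1$ in $\mathcal G$. The index in Lemma \ref{lmm:Rational} equals $[\Lambda:\Lambda_{P^2A}]$. So $q\le H_0^2$, and Lemma \ref{lmm:Finite} gives $H_Y(B_h)\gg q^6$. No prime $p\le q_1$ divides $q$, since $\mathcal G$ would then contain an element of order $p^2$. Thus $q>q_1$.

For each $q$ there are at most $q$ possible classes of $A$ modulo forms integral on $Y$. By Lemma \ref{lmm:Radii}, each class arises from $O(N(Y))$ values of $h$. The sum in (2) is therefore
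\[
\ll N(Y)\sum_{q>q_1}q\cdot q^{-3}\ll\frac{N(Y)}{q_1},
\]
with an implied constant independent of $q_1$. We finish by taking $q_1$ large in terms of $k$ and $\eta$.
\end{proof}

This completes the proof of Theorem \ref{thrm:Main}.

\section{Difference sets and Theorem \ref{thrm:One}}\label{sec:One}

Implied constants may now depend on $d,k,\ell,\eta$, but exponents written $O(1)$ depend only on $d$ and $\eta$. Put $\rho=1-1/(2+\eta)>1/2$. We may assume that $k\ge1$.

Split each $f_i$ into its $d$ monomials, and ask for each to be within $\epsilon_i/d$ of an integer. All our conditions are then unchanged by $n\mapsto-n$. By the pigeonhole principle there is a set of integers $\mathcal A\subseteq[0,x/d]$ of size $\gg x\prod_j\delta_j\prod_i\epsilon_i$ such that every $n\in d\mathcal A-d\mathcal A$ satisfies all the linear conditions.

There remain $r=(d-1)k$ non-linear monomials. Define $\cK\subseteq\R^r$, $\cH$, $M$ and $\psi$ from their tolerances as before. We may assume that $M$ is large. Let $g_h(n)=\sum_{t=2}^d\theta_t(h)n^t$ be the combination of these monomials with coefficients $h$. It suffices to find $C_1=C_1(d,\eta)$ such that, if $\#\mathcal A\ge x^\rho M^{C_1}$, then some non-zero $n\in d\mathcal A-d\mathcal A$ satisfies the non-linear conditions.

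The \emph{score} of a progression $P=\{b+mu:0\le u\le y\}$ is $\#(\mathcal A\cap P)/(y+1)^\rho$. Call $P$ \emph{stable} if no subprogression has a larger score. Cutting $[0,y]$ into $T$ equal intervals and into classes modulo $q$ divides $P$ into \emph{$(q,T)$-pieces}. One of them has at least $1/(qT)$ times the score of $P$. For $g(n)=\sum_{t=2}^d\theta_tn^t$ put
\[
\|g\|_P=\max_t\,y^t\|m^t\theta_t\|,\qquad H_P(g)=\min_{q\ge1}\max(q,\|qg\|_P).
\]
The quantity $\|g\|_P$ does not increase on passing to a subprogression, and on a $(q,T)$-piece it is at most $\|qg\|_P/T$. Let $\E_P$ denote the average over $n=a_1-a_2+\dots-a_{2d}$, where the $a_i$ are independent and uniform in $\mathcal A\cap P$.

\begin{lmm}[Weyl bound on a stable progression]\label{lmm:Weyl}
There is $\sigma=\sigma(d,\eta)\in(0,1]$ such that $|\E_Pe(g(n))|\ll\min(H_P(g),y)^{-\sigma}$ whenever $P$ is stable.
\end{lmm}

\begin{proof}
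We may rescale so that $m=1$. Let $R\ge2$, and suppose that $y$ exceeds a sufficiently large power of $R$. It is enough to show that $|\E_Pe(g(n))|\ge1/R$ implies $H_P(g)\le R^{O(1)}$. Let $v,v_1,v_2,\dots$ be independent copies of $a_1-a_2$. For any interval $I$, stability gives
\begin{equation}\label{eq:Spread}
\mathbb P(v\in I,\ v\equiv c\bmod q)\le\bigl(|I|/(qy)+1/y\bigr)^\rho.
\end{equation}
We claim that if $2\le t\le d$ and $|\E e(\theta v_1\cdots v_t)|\ge1/R$, then $\|q\theta\|\le R^{O(1)}y^{-t}$ for some positive integer $q\le R^{O(1)}$.

For $t=2$, write $\theta=a/q+\beta$ with $(a,q)=1$, $q\le y$ and $|\beta|\le1/(qy)$. Put $T=1+|\beta|y^2$, so that $qT\le2y$, and let $F_c(w)=\E e(acv/q+\beta wv)$. Cover $[-y,y]$ by intervals $I$ of length $y/T$. Using \eqref{eq:Spread} and the inequality $\sup_I|F|^2\ll|I|^{-1}\int_I|F|^2+|I|\int_I|F'|^2$, we get
\[
R^{-2}\le\E|F_{v_1}(v_1)|^2\ll(qT)^{-\rho}\,\frac Ty\sum_{c\bmod q}\int_{-2y}^{2y}\Bigl(|F_c|^2+\Bigl|\frac yTF_c'\Bigr|^2\Bigr).
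\]
Both $F_c$ and $(y/T)F_c'$ are averages of $e(acv/q+\beta wv)$ with bounded coefficients. Insert a Fej\'er kernel and expand the squares. The sum of the integrals is then
\[
\ll qy\,\mathbb P\bigl(v_1\equiv v_2\bmod q,\ |v_1-v_2|\le4y/T\bigr)\ll qy(qT)^{-\rho}.
\]
So $R^{-2}\ll(qT)^{1-2\rho}$, which proves the claim for $t=2$.

For $t\ge3$, induction and the pigeonhole principle give $q_1\le R^{O(1)}$ such that, with probability at least $R^{-O(1)}$, we have $|q_1\theta v-p_v|\le R^{O(1)}y^{1-t}$ for an integer $p_v$. By \eqref{eq:Spread} we may also require $|v|\ge R^{-O(1)}y$. Any two such values satisfy $|p_vv'-p_{v'}v|<1$, so all the $p_v/v$ equal one reduced fraction $a/q_2$. As $q_2\mid v$, \eqref{eq:Spread} gives $q_2\le R^{O(1)}$. The claim follows with $q=q_1q_2$.

We now treat the coefficients of $g$ in decreasing order of degree. Suppose that $q\le R^{O(1)}$ satisfies $\|q\theta_j\|\le R^{O(1)}y^{-j}$ for all $j>t$. For a suitable $T\le R^{O(1)}$, the factor $e(\sum_{j>t}\theta_jn^j)$ varies by at most $1/(2R)$ when each $a_i$ is confined to one $(q,T)$-piece. Hence there are pieces $P_i$ with
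\[
\Bigl|\E_P\prod_i1_{P_i}(a_i)\,e\Bigl(\sum_{j\le t}\theta_jn^j\Bigr)\Bigr|\ge R^{-O(1)}.
\]
Apply the Cauchy--Schwarz inequality in each of $a_1,\dots,a_t$. This removes every factor which does not involve all of these variables, and leaves $|\E e(t!\,\theta_tv_1\cdots v_t)|\ge R^{-O(1)}$. By the claim we may enlarge $q$ to cover $j=t$ as well. On reaching $t=2$ we have $H_P(g)\le R^{O(1)}$.
\end{proof}

\begin{proof}[Proof of Theorem \ref{thrm:One}]
Take $C_1=40/\sigma$, $\tau=1/(10d^{d+1})$ and $L=M^{1/r}$. Let $N(P)$ count the $h\in\cH$ with $\|g_h\|_P\le\tau$. Call a rational subspace $V\subseteq\R^r$ \emph{flat} on $P$ if there are linear forms $\lambda_t$ on $V$ such that
\[
\lambda_t(h)\equiv m^t\theta_t(h)\pmod 1\ \text{ on }V\cap\Z^r,\qquad |\lambda_t|\le\tau y^{-t}\ \text{ on }V\cap\cK.
\]
Flatness passes to subprogressions. Start with $P=[0,x/d]\cap\Z$ and $V=0$. At each stage replace $P$ by a subprogression of maximal score, which is stable, and then make one of the following two moves if possible. We shall see that the score, and hence $y+1$, stays above $M^{23/\sigma}$.

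\smallskip
\textbf{Move 1: some $h_0\in\cH\setminus V$ has $H_P(g_{h_0})\le L$.} Put $V'=V+\R h_0$. Let $z$ be a linear form on $V'$ with kernel $V$ and $z(V'\cap\Z^r)=\Z$. Put $D=|z(h_0)|$ and $E=\max_{V'\cap\cK}|z|\ge D$. There are $q_0\le L$ and reals $\mu_t\equiv q_0m^t\theta_t(h_0)\pmod1$ with $|\mu_t|\le Ly^{-t}$. Define $\lambda_t'$ on $V'$ by $\lambda_t'=q_0\lambda_t$ on $V$ and $\lambda_t'(h_0)=\mu_t$.

Every point of $V'\cap\cK$ is $ch_0+w$ with $|c|\le E$ and $w\in V\cap2E\cK$, so $|\lambda_t'|\le3ELy^{-t}$ there. Also $D(V'\cap\Z^r)\subseteq(V\cap\Z^r)+\Z h_0$. So, with $q=q_0D$ and $T=\lceil3EL/\tau\rceil$, the forms $q^{t-1}D\lambda_t'$ show that $V'$ is flat on each $(q,T)$-piece. We replace $V$ by $V'$ and $P$ by its best piece, losing a factor $O(E^2L^2)$ in the score.

Let $\nu(V)$ be the largest determinant, relative to $V\cap\Z^r$, of $\dim V$ vectors in $V\cap\cK$. Then $\nu(0)=1$ and $\nu(V')\ge E\nu(V)$. Bounding a non-zero coordinate minor gives $\nu(V)\le r!M$. Since this move occurs at most $r$ times, its total cost is $O(L^{2r}M^2)$, which is at most $M^5$.

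\smallskip
\textbf{Move 2: for some $H\in[L,M^{3/\sigma}]$, more than $H^{\sigma/2}N(P)$ of the $h\in\cH$ have $H_P(g_h)\le H$.} For each such $h$, the vector $(m^t\theta_t(h))_t$ is within $H/y^2$ of a point $\xi_h\in(\mathbb Q/\Z)^{d-1}$ whose order $q_h\le H$ satisfies $\|q_hg_h\|_P\le H$.

Suppose that the $q_h$ take more than $H^{\sigma/4}$ values. Let $j\ll1$ be least with $H^{\sigma j/5}\ge M^2$, so that $H^j\le M^{13/\sigma}$. By Lemma \ref{lmm:Orders} there are at least $M^2$ distinct sums $\xi_{h_1}+\dots+\xi_{h_j}$. They are $H^{-2j}$-separated, and $2jH/y^2<H^{-2j}$. So each is determined by $h_1+\dots+h_j$, which takes only $O(M)$ values. This is a contradiction.

Hence one order $q$ is shared by at least $H^{\sigma/4}N(P)$ of the $h$. Passing to the best $(q,\lceil H/\tau\rceil)$-piece multiplies $N(P)$ by at least $H^{\sigma/4}$ and costs at most $H^3$. As $1\le N(P)\le M$, the total cost of these moves is at most $M^{12/\sigma}$.

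\smallskip
The two costs together are at most $M^{17/\sigma}$, as promised, and the process stops at a stable progression $P$ to which neither move applies. Every $h\in\cH$ with $H_P(g_h)\le L$ then lies in $V$, and so has $\|g_h\|_P\le\tau$. Any $h$ with $\|g_h\|_P\le\tau$ has $\operatorname{Re}\E_Pe(g_h(n))\ge1/2$. Sum Lemma \ref{lmm:Weyl} over dyadic ranges of heights between $L$ and $M^{2/\sigma}$, and bound the number of larger heights by $M$. With Lemmas \ref{lmm:Radii} and \ref{lmm:Minorant}, this gives for some $c\gg1$
\[
\E_P\sum_{h\in\cH}a_he(g_h(n))\ge cN(P)-O\bigl(L^{-\sigma/2}N(P)+M^{-1}\bigr)\gg1.
\]
The event $n=0$ contributes $O(M/\#(\mathcal A\cap P))=o(1)$. So $\psi$ is positive at the values of the monomials at some non-zero $n\in d\mathcal A-d\mathcal A$, and $|n|$ is the required integer.
\end{proof}

\end{document}
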